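\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Hypertight approximations of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a transversely oriented Reebless foliation, with continuous tangent plane field, of a closed, connected, oriented 3-manifold other than $S^1\times S^2$. We prove that $\F$ is a $C^0$ limit of positive, and of negative, hypertight contact structures. When $\F$ has no invariant transverse measure, the approximations can be chosen to form a Liouville pair whose Reeb flows are transverse to a nearby isotopic copy of $\F$. This strengthens the approximation theorem of Kazez--Roberts and Bowden and extends a theorem of Zung beyond the $C^2$ category. It also yields a conjecture of Colin and Honda with no smoothness assumption on the foliation.
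\end{abstract}

\maketitle

\section{Introduction}

In \cite{KR}, Kazez and Roberts prove that a taut, transversely oriented foliation of a closed, oriented 3-manifold $M\neq S^1\times S^2$ can be $C^0$ approximated by weakly symplectically fillable, universally tight contact structures of either sign. They assume only that the foliation is $C^{1,0}$, meaning that it has a continuous tangent plane field. Their theorem, and the independent work of Bowden \cite{Bow}, extend the result of Eliashberg and Thurston \cite{ET} for $C^2$ foliations.

These constructions create contact regions near certain curves and then spread them along the leaves, a process that gives no control over Reeb flows. The purpose of this paper is to obtain such control at the same low regularity.

\begin{definition}
A contact structure is {\sl hypertight} if it has a contact form with no contractible closed Reeb orbit. A {\sl Liouville pair} on $M$ consists of a negative contact form $\lambda_-$ and a positive contact form $\lambda_+$ such that $d(e^{-r}\lambda_-+e^{r}\lambda_+)$ is symplectic on $\R\times M$.
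\end{definition}

Throughout, $M$ is a closed, connected, oriented 3-manifold, and foliations have codimension one and are transversely oriented.

\begin{thm}\label{main}
Every Reebless $C^{1,0}$ foliation $\F$ of $M\ne S^1\times S^2$ can be $C^0$ approximated by positive, and by negative, smooth hypertight contact structures. If $\F$ is taut, these are also weakly symplectically fillable.
\end{thm}

Taut foliations are Reebless. A hypertight contact structure is tight on every finite cover by Hofer's theorem \cite{Hof}, and so it is universally tight, since 3-manifold groups are residually finite. Thus Theorem~\ref{main} contains the main theorem of \cite{KR}. It also contains the theorems of Colin \cite{Col} and Bowden \cite{Bow} on universally tight approximations of Reebless foliations.

The closest earlier work is due to Zung \cite{Zung}. He shows that a $C^2$ foliation with no invariant transverse measure is approximated by contact structures whose Reeb flows are transverse to the foliation. He deduces that $C^\infty$ taut foliations of atoroidal manifolds have hypertight approximations. Theorem~\ref{main} drops the smoothness, the hypothesis on measures, and the hypothesis on tori. The first step in its proof is the following extension of Zung's theorem.

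\begin{thm}\label{reeb}
Let $\F$ be a $C^{1,0}$ foliation of $M$ with no invariant transverse measure, and let $\epsilon>0$. There are a foliation $\G$ isotopic to $\F$ and a Liouville pair $(\lambda_-,\lambda_+)$ such that
\begin{enumerate}
\item $T\G$, $\ker\lambda_-$ and $\ker\lambda_+$ are within $\epsilon$ of $T\F$, and
\item the Reeb flows of $\lambda_-$ and $\lambda_+$ are transverse to $\G$.
\end{enumerate}
If $\F$ is $C^{\infty,0}$ and $T\F$ is Lipschitz, one may take $\G=\F$. Conversely, a $C^{1,0}$ foliation transverse to a Reeb flow has no invariant transverse measure.
\end{thm}

Massoni \cite[\S1.1]{Mas} raised the question of whether approximation by Liouville pairs survives for $C^{1,0}$ foliations on which some exact 2-form is positive; see also the survey \cite{Mas2}. Such foliations have no invariant transverse measure, so Theorem~\ref{reeb} answers this question. The isotopy cannot be omitted in general, because there are $C^{1,0}$ foliations with no invariant transverse measure on which no exact 2-form is positive \cite[\S4.2]{Mas}.

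On atoroidal manifolds the measures can be perturbed away.

\begin{thm}\label{atoroidal}
Suppose $M\neq S^1\times S^2$ contains no embedded $\pi_1$-injective torus. Then every Reebless $C^{1,0}$ foliation of $M$ can be $C^0$ approximated by foliations with no invariant transverse measure, and hence by the contact structures of Liouville pairs.
\end{thm}

For $C^\infty$ foliations, a version of this in which the approximating foliation is allowed to be a fibration was deduced by Bowden from work of Bonatti and Firmo \cite{BF}; see \cite{Zh,Zung}.

By a theorem of Calegari \cite{Cal}, every topological foliation of $M$ is isotopic to a $C^{1,0}$ foliation. Theorem~\ref{main} therefore has the following consequence.

\begin{cor}
If $M\neq S^1\times S^2$ admits a Reebless topological foliation, and in particular if it admits a taut one, then $M$ admits hypertight contact structures of both signs.
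\end{cor}

For taut foliations this was conjectured by Colin and Honda \cite[Conjecture~1.5]{CH}. It was known when $M$ is toroidal \cite{CH}, when $b_1(M)>0$ \cite{CH2}, and when the taut foliation is $C^2$ \cite{Zung}.

As in the linear deformations of \cite{ET} and in \cite{Zung}, our contact forms are built from a transverse measure and a leafwise 1-form $\beta$. Zung first finds the measure, using leafwise Brownian motion, and then finds $\beta$. We proceed in the opposite order. Any $\beta$ with $d\beta$ positive on the leaves defines a leafwise Liouville flow. In Section~\ref{weights} we show that the backward flow spreads a ball through its leaf at a subexponential rate. This produces integrable weights on the leaves that are adapted to $\beta$. In Section~\ref{lipschitz} we use such weights to make $T\F$ Lipschitz by a small isotopy, and in Section~\ref{reebflows} we use them to build contact forms.

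The remaining sections deal with invariant measures. Section~\ref{minimal} describes the minimal sets in their supports. Those with enough genus are removed in Section~\ref{removing}. The others are cut by thin, nearly horizontal copies of $T^2\times[0,1]$ in Section~\ref{tori}. In Section~\ref{extension} we extend the contact form across these regions and prove Theorem~\ref{main}.

Two natural questions are not settled here.
\begin{enumerate}
\item If some exact 2-form is positive on $T\F$, can one always take $\G=\F$ in Theorem~\ref{reeb}?
\item Is every contact structure sufficiently close to a taut $C^{1,0}$ foliation hypertight?
\end{enumerate}

\section{Background}\label{background}

Fix a Riemannian metric on $M$. Given a $C^{1,0}$ foliation $\F$, let $\alpha$ be the unit 1-form that defines $T\F$ with its transverse orientation, and let $\Phi$ be a smooth flow positively transverse to $\F$. Orient the leaves so that a 2-form $\omega$ is positive on them when $\alpha\wedge\omega>0$. In particular, if $\lambda$ is a contact form and $\alpha\wedge d\lambda>0$, then the Reeb flow of $\lambda$ is transverse to $\F$. Approximation always means uniform approximation of plane fields, and isotopies are through homeomorphisms.

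In smooth local coordinates $(x,w)\in\R^2\times\R$ in which $\Phi$ is generated by $\partial_w$, the leaves are graphs $w=u(x,t)$. Here $t$ is the height of the graph over a base point. We refer to the coordinates $(x,t)\in D\times I$ as a {\sl chart}.

\begin{definition}
The foliation $\F$ is $C^{\infty,0}$ if, in every chart, all $x$-derivatives of $u$ exist and are continuous in $(x,t)$. It is {\sl Lipschitz} if it is $C^{\infty,0}$ and $T\F$ is a Lipschitz plane field.
\end{definition}

By Gronwall's inequality, the charts and holonomy maps of a Lipschitz foliation are locally bi-Lipschitz.

If $S$ is a compact surface in a leaf, we use $(x,z)\mapsto\Phi_z(x)$ to regard $S\times(-r,r)$ as a subset of $M$ for small $r$, and we speak of {\sl graphs} over $S$. An {\sl invariant measure} is a nonzero, locally finite transverse measure that is preserved by holonomy. Its support is a closed union of leaves. A {\sl minimal set} is a minimal nonempty closed union of leaves.

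We will use the following known results.

\begin{thm}[\cite{Cal,KR2}]\label{smoothleaves}
A $C^{1,0}$ foliation can be approximated by $C^{\infty,0}$ foliations isotopic to it.
\end{thm}

\begin{thm}[Reeb; Novikov; see \cite{CC,Nov,Sol}]\label{novikov}
If a foliation of $M$ has a spherical leaf, then $M=S^1\times S^2$. If a foliation is Reebless, then its leaves are $\pi_1$-injective and its closed transversals are not contractible.
\end{thm}

Conversely, a foliation whose compact leaves are $\pi_1$-injective is clearly Reebless.

\begin{thm}[{\cite{Hae}; see \cite{Bow,CC} and \cite[\S4]{KR}}]\label{structure}
A $C^{1,0}$ foliation has only finitely many minimal sets that are not compact leaves, and each of these meets any open transversal in a set without isolated points. The union of the compact leaves is closed. A compact leaf that passes sufficiently near a given compact leaf $\Sigma$ is a graph over $\Sigma$.
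\end{thm}

\begin{thm}[{\cite[\S8]{KR}}]\label{planes}
Suppose a Reebless $C^{1,0}$ foliation $\F$ has a minimal set consisting of planes. Then $M=T^3$ and every leaf is a plane. If $\F$ is also taut, it can be approximated by smooth fibrations.
\end{thm}

Here {\sl taut} means that a smooth closed transversal passes through each point. The tautness hypothesis in Theorem~\ref{planes} is automatic when $\F$ is Lipschitz. Indeed, $T\F$ is then uniquely integrable and has no closed integral surface; see \cite{CKR} or \cite[Proposition~B.3]{Mas}.

\section{Weights on leaves}\label{weights}

In this section $\F$ is $C^{\infty,0}$. Distances, balls, areas, norms and covariant derivatives are those of the leaves. The leaves are complete and have uniformly bounded geometry. We may therefore fix $K\geq2$ such that a ball of radius $r$ can be covered by $K^{r+1}$ unit balls, a unit ball can be covered by $Kr^{-2}$ balls of radius $r\leq 1$, and a unit ball has area at most $K$.

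Let $\beta$ be a smooth 1-form on $M$. Let $\rho\geq0$ be a smooth function, possibly zero, supported in the open set where $d\beta$ is positive on $T\F$. Define a vector field $Z$ tangent to $\F$ by
\[
\iota_Zd\beta=-\rho\beta\quad\text{on }T\F,
\]
with $Z=0$ where $\rho=0$. Let $\varphi_t$ be its flow on the leaves. On each leaf $\beta(Z)=0$, and hence $\mathcal L_Z\beta=-\rho\beta$. Fix $\kappa\geq1$ with
\[
|Z|\leq\kappa,\qquad |\nabla Z|\leq\kappa,\qquad |Z|\leq\kappa|\beta|.
\]
Write $L_o$ for the leaf through $o$.

\begin{prop}\label{weight}
There are a constant $C$ and functions $f_o:L_o\to(0,1]$, for $o\in M$, such that $f_o(p)$ is a Borel function of $(o,p)$ and
\begin{enumerate}
\item $f_o(o)=1$ and $\log f_o$ is $C$-Lipschitz,
\item $Zf_o\geq-\frac12f_o$ almost everywhere, and
\item $\int_{L_o}f_o\leq C$.
\end{enumerate}
\end{prop}

The proof rests on Lemma~\ref{entropy}, a leafwise analogue of the fact that flows on compact surfaces have zero entropy \cite{You}. The difficulty comes from the zeros of $Z$, which may be arbitrarily degenerate and near which $\varphi_t$ may expand exponentially. Let $\tau_\delta(p,t)$ be the Lebesgue measure of the set of $s\in[0,t]$ with $|Z(\varphi_sp)|<\delta$.

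\begin{lemma}\label{derivative}
For $\epsilon,\delta\in(0,1)$ there is $B=B(\epsilon,\delta)\geq1$ such that, for all $p$ and all $t\ge0$,
\[
\|D\varphi_t(p)\|\leq B\exp\big(\epsilon t+2\kappa\,\tau_\delta(p,t)\big).
\]
\end{lemma}

\begin{proof}
Put $c=\epsilon\delta^2/(2\kappa)$. For a nonzero vector $v$ tangent to a leaf, set
\[
q(v)=\frac{|v|^2}{|Z|^2+c},\qquad Q(v)=q(v)+A\beta(v)^2,
\]
where $A>0$ is chosen below. Transport $v$ by $D\varphi_t$. Since $\mathcal L_Z\beta=-\rho\beta$, the term $\beta(v)^2$ does not increase. With $S(v)=\langle\nabla_vZ,v\rangle/|v|^2$ we have
\[
\frac{q'}{2q}=S(v)-\frac{|Z|^2}{|Z|^2+c}\,S(Z),
\]
where the last term is zero if $Z=0$. Thus $q'\leq4\kappa q$ everywhere.

Suppose $|Z|\geq\delta$, and let $\theta\in[0,\pi/2]$ be the angle between the lines spanned by $v$ and $Z$. If $\theta\leq\epsilon/(4\kappa)$, then
\[
q'/(2q)\leq2\kappa\theta+\kappa c/\delta^2\leq\epsilon.
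\]
Otherwise $|\beta(v)|=|\beta||v|\sin\theta\geq(\delta/\kappa)\sin(\epsilon/(4\kappa))\,|v|$. So, for a sufficiently large $A$,
\[
q'\leq4\kappa|v|^2/\delta^2\leq2\epsilon A\beta(v)^2.
\]
We have shown that $Q'\leq2\epsilon Q$ where $|Z|\geq\delta$, and that $Q'\leq4\kappa Q$ everywhere. Since $Q(v)$ is uniformly comparable to $|v|^2$, the lemma follows.
\end{proof}

Let $N(T)$ be the least number such that the image under $\varphi_T$ of any unit ball, in any leaf, can be covered by $N(T)$ unit balls.

\begin{lemma}\label{entropy}
$\liminf_{T\to\infty}\frac1T\log N(T)=0$.
\end{lemma}

\begin{proof}
Fix $\epsilon\in(0,1)$. We begin with three covering estimates. First, since $|Z|\leq\kappa$, we have $N(T)\leq K^{3\kappa T}$ for $T\geq1$.

Second, fix $\delta\in(0,1)$, and call $p$ {\sl fast} if $\tau_\delta(p,T)\leq\epsilon T$. Put
\[
D=B(\epsilon,\delta/2)\,e^{3\kappa\epsilon T},\qquad r=\delta/(4\kappa D).
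\]
Let $\sigma$ be a path of length at most $r$ that starts at a fast point $p$. Let $t\le T$, and suppose that $\varphi_s\sigma$ has length at most $\delta/(2\kappa)$ for all $s\leq t$. Then $|Z|$ varies by at most $\delta/2$ along each $\varphi_s\sigma$, so $\tau_{\delta/2}(p',t)\leq\epsilon T$ for every $p'\in\sigma$. By Lemma~\ref{derivative}, $\varphi_t\sigma$ has length at most $Dr=\delta/(4\kappa)$. By continuity, this bound therefore holds for all $t\leq T$. Now cover a unit ball by $4Kr^{-2}$ balls of radius $r/2$. Each of these that contains a fast point is mapped by $\varphi_T$ into a unit ball. Since $r^{-2}$ is a constant multiple of $e^{6\kappa\epsilon T}$, the images of the fast points are covered by $e^{7\kappa\epsilon T}$ unit balls once $T$ is large in terms of $\epsilon$ and $\delta$.

Third, call $p$ {\sl slow} if $|Z(\varphi_sp)|<e^{-\kappa T}/T$ for some $s\in[0,T]$. Since $|\nabla Z|\le\kappa$, the speed of $p$ is then at most $1/T$ throughout $[0,T]$. So the images of the slow points of a unit ball are covered by $K^3$ unit balls, and $K^3\le e^{7\kappa\epsilon T}$ for large $T$.

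To combine these estimates, we use several scales. Let $n\geq\epsilon^{-2}$ be an integer and let $\delta_1=1/2$. For $k=1,\dots,n$, choose an integer $T_k\geq1/\epsilon$ for which the estimates hold with $(\delta,T)=(\delta_k,T_k)$, and put
\[
\delta_{k+1}=\min\big(\delta_k/2,\;e^{-\kappa T_k}/T_k\big).
\]
Let $T$ be a common multiple of the $T_k$. The sets $W_k=\{\delta_{k+1}\leq|Z|<\delta_k\}$ are disjoint. Hence, for each orbit segment of duration $T$, there is a $k$ such that the segment spends time at most $\epsilon^2T$ in $W_k$. Cut the segment into blocks of duration $T_k$. Label a block fast or slow if its initial point has that property for $(\delta_k,T_k)$, and {\sl bad} if it has neither. A bad block spends time greater than $\epsilon T_k$ in $W_k$, so the bad blocks have total duration at most $\epsilon T$.

There are $n$ choices of $k$, and at most $3^{T/T_k}\leq3^{\epsilon T}$ sequences of labels for each. For a fixed $k$ and a fixed sequence, apply the three estimates block by block. This gives
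\[
N(T)\leq n\,3^{\epsilon T}\,e^{7\kappa\epsilon T}\,K^{3\kappa\epsilon T}.
\]
Let $T\to\infty$ through common multiples, and then let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weight}]
By Lemma~\ref{entropy}, there is $T$ with $2K^3N(T)<e^{T/2}$. Put $C_0=e^{\kappa T}\log(2K)$. Define the {\sl cost} of a piecewise $C^1$ path $\gamma:[0,\tau]\to L_o$ to be
\[
\int_0^\tau\Big(\tfrac12+C_0\,|\gamma'(t)-Z(\gamma(t))|\Big)\,dt .
\]
Let $\ell_o(p)$ be the infimum of the costs of paths from $o$ to $p$, of any duration, and set $f_o=e^{-\ell_o}$. A path can be lifted to nearby leaves along a chain of charts, and its cost varies continuously. Since countably many chains suffice, $\ell_o(p)$ is Borel.

Appending a geodesic traversed very quickly shows that $\ell_o$ is $C_0$-Lipschitz. Appending an orbit segment shows that $\ell_o(\varphi_tp)\leq\ell_o(p)+t/2$ for $t\geq0$. This proves (1) and (2).

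For (3), consider a path $\gamma$ from $o$ with $nT\leq\tau<(n+1)T$. For $0\le j\le n$, let $e_j$ be the integral of $|\gamma'-Z|$ over $[jT,(j+1)T]\cap[0,\tau]$, and put $m_j=\lfloor e^{\kappa T}e_j\rfloor$. Then
\[
e^{-\mathrm{cost}(\gamma)}\leq e^{-nT/2}\prod_{j=0}^n(2K)^{-m_j}.
\]
For $j<n$, the path $s\mapsto\varphi_{T-s}\gamma(jT+s)$ joins $\varphi_T\gamma(jT)$ to $\gamma((j+1)T)$, and its length is at most $m_j+1$. Also, $\gamma(\tau)$ is within $\kappa T+m_n+1$ of $\gamma(nT)$. So the endpoints of all paths with given $n,m_0,\dots,m_n$ are covered by
\[
K^{\kappa T}N(T)^n\prod_{j=0}^nK^{m_j+3}
\]
unit balls. Summing over these data, we obtain
\[
\int_{L_o}f_o\leq K^{\kappa T+1}\sum_{n\geq0}\big(N(T)e^{-T/2}\big)^n(2K^3)^{n+1}.
\]
The right side is finite and independent of $o$.
\end{proof}

\section{Lipschitz approximation}\label{lipschitz}

Deroin, Kleptsyn and Navas \cite{DKN} conjugate countable groups of circle homeomorphisms to groups of Lipschitz maps by summing translates of Lebesgue measure with exponentially decaying weights. We use the same idea, followed by an averaging step that controls the tangent planes.

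\begin{prop}\label{lip}
Every $C^{1,0}$ foliation can be approximated by Lipschitz foliations isotopic to it.
\end{prop}

\begin{proof}
By Theorem~\ref{smoothleaves}, we may assume that $\F$ is $C^{\infty,0}$. Apply Proposition~\ref{weight} with $\rho=0$. Convolve each $f_o$ along $L_o$ with a fixed bump function of the distance, constant near zero and supported below the injectivity radius. The resulting positive functions $\bar f_o$ still have uniformly bounded integrals. Since $\log f_o$ is uniformly Lipschitz, their leafwise derivatives of order $j$ are bounded by $C_j\bar f_o$, with $C_j$ independent of $o$.

Define a measure on segments $J$ of flow lines of $\Phi$ by
\[
\mu(J)=\int_M\ \sum_{p\in J\cap L_o}\bar f_o(p)\ d\mathrm{vol}(o).
\]
If $J$ lies in a chart, the sum is at most a constant times $\int_{L_o}\bar f_o$, so $\mu$ is locally finite. It has no atoms, because leaves have zero volume. It is positive on open segments, because their saturations are open. In a chart $D\times I$, let $\mu_x$ be the measure on $I$ obtained from the segment over $x$. Differentiating under the integral, we see that $\mu_x$ depends smoothly on $x$ and, after enlarging the $C_j$, that
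\begin{equation}\label{harnack}
|\partial_x^j\mu_x|\leq C_j\,\mu_x .
\end{equation}

Let $k\geq0$ be a smooth even function with integral one that is positive exactly on $(-\delta,\delta)$ and is nonincreasing on $[0,\delta]$. We obtain $k$ for all $\delta$ by rescaling a single function. Put $\bar k(r)=\int_{-\infty}^rk$. Let $H_p(r)$ be the signed $\mu$-length of the orbit segment from $p$ to $\Phi_rp$. Define $h_\delta(p)=\Phi_\tau(p)$, where $\tau\in(-\delta,\delta)$ is the unique solution of
\[
\int k(r)\,H_p(\tau+r)\,dr=0 .
\]
On the flow line through $p$, parametrized by time, $h_\delta$ is the increasing homeomorphism $(H_p*k)^{-1}\circ H_p$. It depends continuously on $p$ and $\delta$. So the maps $h_\delta$ form an isotopy of $M$ starting at the identity. We show that $h_\delta(\F)$ is Lipschitz and that its tangent planes tend to $T\F$ as $\delta\to0$.

Work in a compact part of a chart, with $\delta$ small. Put
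\[
G(x,t)=\mu_x\{s\leq t\},\qquad H(x,w)=\int\bar k\big(w-u(x,s)\big)\,d\mu_x(s).
\]
The function $H$ is smooth, with $\partial_wH>0$, and all $x$-derivatives of $G$ are continuous. The leaves of $h_\delta(\F)$ are the graphs $w=v(x,t)$ determined by
\begin{equation}\label{implicit}
H(x,v(x,t))=G(x,t).
\end{equation}
Hence $h_\delta(\F)$ is $C^{\infty,0}$. In the smooth coordinates $(x,H)$, its leaves are the graphs of the functions $G(\cdot,t)$. By \eqref{harnack}, $\partial_xG$ and $\partial_x^2G$ are bounded, and
\[
|\partial_xG(x,t)-\partial_xG(x,t')|\leq C_1|G(x,t)-G(x,t')|.
\]
So the tangent plane field is Lipschitz.

Finally, write $r(s)=v(x,t)-u(x,s)$ and $E(s)=\mathbf 1_{s\leq t}-\bar k(r(s))$. Differentiating \eqref{implicit} gives
\begin{equation}\label{slope}
\partial_xv\int k(r(s))\,d\mu_x=\int k(r(s))\,\partial_xu(x,s)\,d\mu_x+\int E\,d(\partial_x\mu_x).
\end{equation}
By \eqref{implicit}, $\int E\,d\mu_x=0$, so $|E|$ has the same integral over $\{s\leq t\}$ as over $\{s>t\}$. If $r(t)\geq0$, then for $s\leq t$ we have $r(s)\geq0$, and therefore $|E(s)|\leq\delta k(r(s))$. If $r(t)\leq0$, the same bound holds for $s>t$. In either case,
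\[
\int|E|\,d\mu_x\leq2\delta\int k(r(s))\,d\mu_x .
\]
By \eqref{harnack} and \eqref{slope}, $\partial_xv$ is within $2C_1\delta$ of an average of slopes of $\F$ at points within height $\delta$ of $(x,v)$. The result follows from the uniform continuity of $T\F$.
\end{proof}

\section{Transverse Reeb flows}\label{reebflows}

We now prove a relative form of Theorem~\ref{reeb}.

\begin{thm}\label{relative}
Let $\F$ be a Lipschitz foliation, and let $X\subset M$ be a compact set that contains the support of no invariant measure. For every $\epsilon>0$ there are smooth 1-forms $\lambda_\pm$ on $M$ such that, on $X$,
\begin{enumerate}
\item $\pm\lambda_\pm\wedge d\lambda_\pm>0$,
\item $\alpha\wedge d\lambda_\pm>0$, and
\item $\pm\lambda_\pm/|\lambda_\pm|$ is within $\epsilon$ of $\alpha$.
\end{enumerate}
If $X=M$, then $(\lambda_-,\lambda_+)$ can be chosen to be a Liouville pair.
\end{thm}

The first step is Sullivan's argument \cite{Sul}. We include it in order to check the regularity.

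\begin{lemma}\label{sullivan}
There is a smooth 1-form $\beta$ with $\alpha\wedge d\beta>0$ on $X$.
\end{lemma}

\begin{proof}
If not, the Hahn--Banach theorem gives a nonzero positive measure $m$ on $X$ such that $\int d\theta(e_1,e_2)\,dm=0$ for every smooth 1-form $\theta$. Here $e_1,e_2$ is an oriented orthonormal basis of $T\F$.

In a chart, let $X_1,X_2$ be the Lipschitz vector fields tangent to $\F$ that lift $\partial_{x_1},\partial_{x_2}$. Let $b$ be a smooth, compactly supported function of $(x,t)$. Then $b$ is Lipschitz in $(x,w)$, and $X_jb$ is continuous. Denote mollification in $(x,w)$ at scale $\delta$ by a subscript. Since $X_j$ and $b$ are Lipschitz, $X_jb_\delta-(X_jb)_\delta=O(\delta)$. So $X_jb_\delta\to X_jb$ uniformly. Taking $\theta=b_\delta\,dx_i$, we find that in the coordinates $(x,t)$ both $x$-derivatives of the measure $m/|X_1\wedge X_2|$ vanish. Thus $m$ is locally the product of leafwise area with a transverse measure. These transverse measures agree on overlaps, and they define an invariant measure supported in $X$, a contradiction.
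\end{proof}

Fix such a $\beta$, and put $\Omega=\alpha\wedge d\beta$. Choose $\rho$ as in Section~\ref{weights} with $\rho=1$ on a neighborhood $U$ of $X$.

\begin{lemma}\label{current}
There is $g\in L^1(M)$, bounded below by a positive constant, with the following properties.
\begin{enumerate}
\item The integral of $g$ over any ball of radius $\delta$ in $M$ is $o(\delta^2)$, uniformly in the center.
\item The distributional derivative of $\eta=g\alpha$ is an $L^1$ form satisfying $|d\eta|\leq Cg$ and $\alpha\wedge d\eta=0$.
\item $\beta\wedge d\eta\geq-\frac12g\,\Omega$ on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_o$ be given by Proposition~\ref{weight}. Define a finite measure on $M$ by
\[
m(E)=\int_M\Big(\int_{E\cap L_o}f_o\Big)\,d\mathrm{vol}(o).
\]
Recall that charts and holonomy maps are locally bi-Lipschitz. If $E$ has zero volume, it follows that the leaves meeting $E$ in positive area form a set of zero volume. Hence $m=g\,\mathrm{vol}$ for some $g\in L^1$. Cover $M$ by finitely many charts. In each, $f_o$ has a uniform positive lower bound on the plaque through $o$. By Fubini's theorem, $g$ has a positive lower bound.

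A ball of radius $\delta$ lies in a subset $D'\times J$ of one of these charts $D\times I$, where $D'$ has area $O(\delta^2)$ and $J$ has length $O(\delta)$. Since $\log f_o$ is uniformly Lipschitz,
\[
m(D'\times J)\leq O(\delta^2)\,m(D\times J).
\]
As $g\in L^1$, the last factor tends to zero uniformly. This proves (1).

Let $\theta$ be a smooth 1-form. The leaves are complete and both $f_o$ and $|df_o|$ are integrable, so we may integrate by parts:
\begin{align*}
\int_Md\eta\wedge\theta=\int_M\eta\wedge d\theta
&=\int_M\Big(\int_{L_o}f_o\,d\theta\Big)\,d\mathrm{vol}(o)\\
&=-\int_M\Big(\int_{L_o}df_o\wedge\theta\Big)\,d\mathrm{vol}(o).
\end{align*}
This is at most $C\int_Mg\,\big|\theta|_{T\F}\big|$ in absolute value, which proves (2). On $U$ we have $\beta=-\iota_Zd\beta$ along the leaves, and therefore
\[
-df_o\wedge\beta=(Zf_o)\,d\beta\geq-\tfrac12f_o\,d\beta.
\]
Taking $\theta=\chi\beta$, with $\chi\geq0$ supported in $U$, proves (3).
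\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
Choose a smooth framing $V_1,V_2,V_3$ of $M$. For $s\in\R^3$, let $\psi_s$ be the time one map of $\sum s_iV_i$. Let $k_\delta$ be a standard mollifier supported in $\{|s|\leq\delta\}$, and set
\[
\eta_\delta=\int k_\delta(s)\,\psi_s^*\eta\,ds,\qquad g_\delta=\int k_\delta(s)\,g\circ\psi_s\,ds .
\]
These are smooth, because $s\mapsto\psi_s(p)$ is a diffeomorphism near $0$. The functions $g_\delta$ have a common positive lower bound. By Lemma~\ref{current}(1),
\begin{equation}\label{small}
\delta\max g_\delta\longrightarrow0\quad\text{as }\delta\to0 .
\end{equation}
Pullback commutes with $d$. Since $\alpha$, $\beta$ and $\Omega$ are Lipschitz, $\psi_s^*$ changes each of them by $O(\delta)$. Lemma~\ref{current} therefore gives the following estimates on $X$:
\begin{align*}
\eta_\delta&=g_\delta\big(\alpha+O(\delta)\big),& d\eta_\delta&=O(g_\delta),\\
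\alpha\wedge d\eta_\delta&=O(\delta g_\delta),&\beta\wedge d\eta_\delta&\geq-g_\delta\big(\tfrac12\Omega+O(\delta)\big).
\end{align*}
The first three imply that $\eta_\delta\wedge d\eta_\delta=O(\delta g_\delta^2)$.

For $t>0$ and $|\tau|\leq1$, put
\[
\Theta_\tau=t\,\eta_\delta\wedge d\beta+t\tau^2\,\beta\wedge d\eta_\delta+\tau\big(\eta_\delta\wedge d\eta_\delta+t^2\beta\wedge d\beta\big).
\]
The estimates show that on $X$, uniformly in $\tau$,
\[
\Theta_\tau\geq t g_\delta\Big(\tfrac12\Omega-O(\delta)-O(\delta g_\delta/t)-O(t)\Big).
\]
Choose $t$ small, and then $\delta$ small. By \eqref{small}, every $\Theta_\tau$ is positive on $X$.

Set $\lambda_\pm=t\beta\pm\eta_\delta$. Then $\pm\lambda_\pm\wedge d\lambda_\pm=\Theta_{\pm1}$, which proves (1). Next,
\[
\alpha\wedge d\lambda_\pm=t\,\Omega+O(\delta g_\delta),\qquad \pm\lambda_\pm=g_\delta\big(\alpha+O(\delta)+O(t)\big),
\]
so (2) and (3) hold for the same order of choices. Finally, on $\R\times M$,
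\[
\big(d(e^{-r}\lambda_-+e^r\lambda_+)\big)^2=8\cosh^2(r)\,dr\wedge\Theta_{\tanh r}.
\]
This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reeb}]
If $\F$ is Lipschitz, let $\G=\F$. Otherwise, obtain $\G$ from Proposition~\ref{lip}. Since $\G$ is isotopic to $\F$, it has no invariant measure. Apply Theorem~\ref{relative} to $\G$ with $X=M$.

Conversely, if the Reeb flow of $\lambda$ is transverse to a foliation, then $d\lambda$ has a constant nonzero sign on the leaves. But an exact 2-form integrates to zero against an invariant measure, by Stokes' theorem on plaques and a partition of unity.
\end{proof}

\section{Minimal sets}\label{minimal}

In this section $\F$ is $C^{\infty,0}$.

\begin{definition}
A minimal set is {\sl measured} if it lies in the support of an invariant measure.
\end{definition}

Every compact leaf is measured, and the support of every invariant measure contains a measured minimal set.

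\begin{lemma}\label{fix}
Let $h$ be a holonomy map between open subintervals of one transversal, and suppose that $h$ has a fixed point. Then $h$ fixes every point of its domain that lies in the support of an invariant measure.
\end{lemma}

\begin{proof}
Let $\nu$ be invariant. Measuring from the fixed point shows that the open interval between $t'$ and $h(t')$ has $\nu$-measure zero for every $t'$. If $h(t)\neq t$, then this interval contains $t$ for a suitable $t'$ near $t$.
\end{proof}

Let $\Lambda$ be a measured minimal set, and let $S$ be a compact connected surface in a leaf of $\Lambda$. Apply Lemma~\ref{fix} to generators of $\pi_1S$. We obtain an open interval $J$ about $0$, in the fiber over a base point, such that the leaf through each $t\in\Lambda\cap J$ contains a graph $S_t$ over $S$ passing through $t$. These graphs are pairwise disjoint.

\begin{lemma}\label{types}
Suppose $\F$ is Reebless. A noncompact leaf $L$ of a measured minimal set $\Lambda$ is a plane, is a cylinder, or contains a one-holed torus.
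\end{lemma}

\begin{proof}
The leaf $L$ has polynomial area growth, by an argument of Plante \cite{Pla} that we recall. Let $\nu$ be an invariant measure whose support contains $\Lambda$, and take a finite regular cover by charts. In terms of the distribution functions of $\nu$ on the transversals, the transition maps become finitely many translations. Hence plaque chains of length $n$ starting from a given plaque reach only polynomially many values of these functions. A distribution function is at most two-to-one on the support of $\nu$, so the chains reach only polynomially many plaques.

Suppose the lemma fails. Then $L$ is planar with at least three ends, and so it contains a compact pair of pants $S$ whose boundary curves are essential. By Theorem~\ref{novikov}, the boundary curves of every graph $S_t$ are essential in $M$. If $S_t\subset L$, planarity then implies that $L\setminus S_t$ has three components, all unbounded. Since $\Lambda$ is compact and minimal, there is $R$ such that every point of $L$ is within distance $R$ in $L$ of some $S_t$.

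Let $W$ be a component of $L\setminus S_t$, and choose a point of $W$ at distance $R+1$ from $S_t$. Some $S_{t'}$ comes within $R$ of this point, and this $S_{t'}$ lies in $W$. The two components of $L\setminus S_{t'}$ that miss $S_t$ are contained in $W$. Repeat the construction in each of them. After $n$ steps we have $2^n$ disjoint graphs in a ball of radius $O(n)$. This contradicts polynomial growth.
\end{proof}

\section{Removing invariant measures}\label{removing}

The goal of this section is the following.

\begin{thm}\label{reduce}
A Reebless $C^{1,0}$ foliation of $M\neq S^1\times S^2$ can be approximated by Reebless Lipschitz foliations with finitely many measured minimal sets, each of which is a torus leaf or contains a cylinder leaf.
\end{thm}

That compact leaves of higher genus can be perturbed away is a theme of \cite{BF,Tsu}. We give a direct argument, which takes advantage of the absence of transverse smoothness.

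For a closed surface $\Sigma$ and a closed, nonexact 1-form $\omega$ on $\Sigma$, we call
\[
\ker\big(ds-s(1-s)\omega\big)
\]
a {\sl spiral} on $\Sigma\times[0,1]$. Each of its interior leaves accumulates on both boundary leaves. A spiral can be inserted between two graphs $u_0<u_1$ over $\Sigma$ by means of the map $(x,s)\mapsto(x,(1-s)u_0+su_1)$. If $u_0$ and $u_1$ are $C^1$ small, the resulting leaves are nearly horizontal.

\begin{lemma}\label{finite}
A $C^{\infty,0}$ foliation $\F$ with no spherical leaf can be approximated by $C^{\infty,0}$ foliations with finitely many minimal sets, each of which is a minimal set of $\F$.
\end{lemma}

\begin{proof}
We use Theorem~\ref{structure}. For each compact leaf $\Sigma$, choose compact leaves that are graphs of $C^1$ small functions $u_-\leq0\leq u_+$ over $\Sigma$. Take $u_\pm=0$ only if no compact leaves accumulate on $\Sigma$ from that side. The closed region between these graphs contains a neighborhood of $\Sigma$ in the union of the compact leaves. We may assume that every compact leaf in the region is a $C^1$ small graph.

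Finitely many of these regions cover the compact leaves. Cut $M$ along all of their boundary leaves. Each piece that lies in one of the regions is bounded by two $C^1$ small graphs, and we replace the foliation on it by a spiral. Finitely many compact leaves remain, and no minimal set is created.
\end{proof}

Next we change the holonomy over a handle. Let $S$ be a one-holed torus in a leaf, with base point $x_0\in\partial S$. For $x$ in the universal cover $\tilde S$, let $u(x,t)$ be the height over $x$ of the leaf that has height $t$ over a fixed lift of $x_0$. The holonomy representation $h$ is determined by
\[
u(\gamma x,h(\gamma)t)=u(x,t),\qquad\gamma\in\pi_1S.
\]
Choose a basis of $\pi_1S$ whose commutator is the boundary loop, and let $a,b$ be its images under $h$. They are increasing homeomorphisms, defined near $0$ and fixing $0$. We write $[a,b]=aba^{-1}b^{-1}$.

\begin{lemma}\label{handle}
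Suppose $a',b'$ are increasing homeomorphisms that agree with $a,b$ outside an interval $I$ lying sufficiently near $0$, and suppose $[a',b']=[a,b]$. Then there is a $C^{\infty,0}$ foliation $\F'$ whose holonomy over $S$ is given by $a',b'$. It agrees with $\F$ over a collar of $\partial S$ and outside $S\times(-r,r)$. As $I$ shrinks to $0$, we have $r\to0$ and $T\F'\to T\F$. If $a$ and $b$ preserve $I$, then only the region between the graphs through the endpoints of $I$ is changed.
\end{lemma}

\begin{proof}
Let $h'$ be defined on words by $a',b'$. Cover $S$ by a collar $U_0$ of $\partial S$ and finitely many interior disks $U_i$, and let $\chi_i$ be a subordinate partition of unity. Choose lifts $\tilde U_i$, with $\tilde U_0$ containing the base point. For $x\in\gamma\tilde U_i$, put
\[
u_i(x,t)=u\big(\gamma^{-1}x,h'(\gamma)^{-1}t\big)=u\big(x,h(\gamma)h'(\gamma)^{-1}t\big).
\]
This is well defined for $i=0$ because $h$ and $h'$ agree on the boundary loop. It is enough to work near a compact fundamental domain. Only finitely many words $\gamma$ then occur, and all the maps are defined on a fixed interval about $0$.

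The function $v=\sum\chi_iu_i$ is strictly increasing in $t$ and satisfies $v(\gamma x,h'(\gamma)t)=v(x,t)$. Its graphs therefore define a foliation near $S$ with holonomy $h'$. Near $\partial S$ these graphs are leaves of $\F$. Each of the finitely many maps $h(\gamma)h'(\gamma)^{-1}$ is the identity outside an interval that shrinks to $0$ with $I$. Outside that interval $v=u$. Inside it, $v$ and $\partial_xv$ are uniformly small, since $u(\cdot,0)=0$. If $a$ and $b$ preserve $I$, the interval can be taken to be $I$.
\end{proof}

The first part of the next lemma is the familiar fact that an increasing homeomorphism of an interval is a commutator; compare \cite[Lemma~3.1]{Li}.

\begin{lemma}\label{commutator}
In each of the following cases there are $a',b'$ that agree with $a,b$ outside $I$, such that $[a',b']=[a,b]$ and $b'$ has no fixed point in $I$.
\begin{enumerate}
\item $I=(p,q)$, where $p<q$ are fixed by both $a$ and $b$.
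\item $I=(-q,q)$ for certain arbitrarily small $q>0$, provided that $a$ and $b$ are the identity on $\{t\leq0\}$, and that either $a$ has arbitrarily small positive fixed points or $b$ has no small positive fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=[a,b]$. The equation to be solved is $a'b'=(cb')a'$.

In case (1), choose a homeomorphism $b'$ of $[p,q]$ with $b'<\min(\id,c^{-1})$ on $I$. Both $b'$ and $cb'$ move every point of $I$ down, so some increasing homeomorphism $a'$ of $[p,q]$ conjugates the first to the second.

In case (2), let $q$ be a small positive fixed point of $a$ under the first alternative, and any small positive number under the second. If $b(q)=q$, apply (1). Otherwise put $q_0=\min(q,a(q))$. Since $cb=aba^{-1}$, the function $b-\id$ on $[q_0,q]$ and the function $cb-\id$ on $[q_0,a(q)]$ are nowhere zero and have the same sign.

Change $b$ on $(-q,q_0)$ to $b'$, so that $b'-\id$ and $cb'-\id$ have this sign on $(-q,q_0]$. Explicitly, start with $\min(\id,c^{-1})$ if the sign is negative, or with $\max(\id,c^{-1})$ if it is positive, and rescale its values affinely about $-q$ so that $q_0$ is sent to $b(q_0)$. Now $b'$ and $cb'$ both fix $-q$, and they have no fixed points in $(-q,q]$ and $(-q,a(q)]$ respectively.

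Let $J$ be the closed interval between $q$ and $b'(q)=b(q)$. The map $a$ sends $J$ onto the interval between $a(q)$ and $cb'(a(q))$. These are fundamental intervals for $b'$ and $cb'$, and their downward iterates converge to $-q$. Let $a'=a$ on $J$, above $J$, and on $\{t\leq-q\}$. Extend $a'$ over the downward iterates of $J$ by the equation $a'b'=(cb')a'$. The equation then holds for $t\leq q$ by construction. For $t\geq q$ it reduces to $ab=cba$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce}]
By Proposition~\ref{lip}, we may assume that $\F$ is Lipschitz. If some minimal set consists of planes, use Theorem~\ref{planes} to replace $\F$ by a fibration. Now apply Lemma~\ref{finite}. We obtain a Reebless $C^{\infty,0}$ foliation, still called $\F$, with finitely many measured minimal sets, none of which consists of planes.

Let $\Lambda$ be a measured minimal set that is not a torus leaf and contains no cylinder leaf. We will make an arbitrarily small change to $\F$, after which every invariant measure comes from an invariant measure of $\F$ whose support misses $\Lambda$. This lowers the number of measured minimal sets and creates no new ones. In particular it creates no compact leaf, so the result is Reebless. Induction, followed by a second application of Proposition~\ref{lip}, then completes the proof.

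Suppose first that $\Lambda$ is not a compact leaf. By Lemma~\ref{types}, some leaf of $\Lambda$ contains a one-holed torus $S$. By Lemma~\ref{fix}, $a$ and $b$ fix all points of $\Lambda$ near $0$. Choose such points $p<q$, close to $0$, so that $I=(p,q)$ meets $\Lambda$. Apply Lemmas~\ref{commutator}(1) and~\ref{handle}. The map $b'$ fixes $p$ and no point of $I$. By Lemma~\ref{fix}, the support of any invariant measure of the new foliation misses $I$, and hence misses the altered region. The measure is therefore an invariant measure of $\F$. Its support misses $\Lambda$, since every leaf of $\Lambda$ meets $I$.

Suppose next that $\Lambda$ is a compact leaf $\Sigma$, and that $\Sigma$ contains a one-holed torus $S$ whose holonomy is trivial on one side. By symmetry, take this side to be $\{t\leq0\}$. If $a$ has no small positive fixed point, replace the basis $(a,b)$ by $(aba^{-1},a^{-1})$, which has the same commutator. Then Lemma~\ref{commutator}(2) applies. Generate $\pi_1\Sigma$ by this basis together with finitely many loops in $\Sigma\setminus\operatorname{int}S$. Let $J$ be an open interval about $0$ on which their holonomy maps are defined and which meets no other compact leaf. Apply Lemma~\ref{handle} with $I=(-q,q)$ so small that every leaf entering the altered region meets $J$.

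The maps $a',b'$ fix $-q$. The holonomy maps of the other generators are unchanged and fix $0$. Suppose $t\in J$ lies in the support of an invariant measure of the new foliation. By Lemma~\ref{fix}, all of these maps fix $t$. Since $b'$ does, $t\notin I$. So the original holonomy maps also fix $t$, and $t$ lies on a compact leaf of $\F$. This forces $t=0\in I$, a contradiction. Hence every invariant measure avoids the altered region, and it is an invariant measure of $\F$ whose support misses $\Sigma$.

Finally, let $\Lambda=\Sigma$ be any compact leaf of genus at least two. Choose a one-holed torus $S\subset\Sigma$ and a closed, nonexact 1-form $\omega$ on $\Sigma$ that vanishes on $S$. Push the upper side of $\Sigma$ up by $z\mapsto z+\delta\chi(z)$, where $\chi$ is a fixed cutoff function equal to $1$ near $0$. Fill the gap $\Sigma\times[0,\delta]$ with the spiral of $\omega$. For small $\delta$ this is a small change. It replaces $\Sigma$ by two compact leaves of the kind just treated, and we remove each of them in turn. A closed union of leaves that misses both of them also misses the spiral. So every invariant measure of the final foliation comes from an invariant measure of $\F$ whose support misses $\Sigma$.
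\end{proof}

\section{Transverse tori}\label{tori}

The measured minimal sets that remain will be cut by nearly horizontal tori.

\begin{definition}
An {\sl $\epsilon$-slab} for $\F$ is a smoothly embedded, $\pi_1$-injective copy of $T^2\times[0,1]$, with positively oriented coordinates $(x,y,z)$, such that
\begin{enumerate}
\item $dz/|dz|$ is within $\epsilon$ of $\alpha$, and
\item for $i=0,1$, there is a constant linear combination $\omega_i$ of $dx$ and $dy$ with $dz\wedge\omega_i\wedge\alpha>0$ along $T^2\times\{i\}$.
\end{enumerate}
\end{definition}

\begin{prop}\label{slabs}
Let $\F$ be a Reebless Lipschitz foliation with finitely many measured minimal sets, each of which is a torus leaf or contains a cylinder leaf. For every $\epsilon>0$ there are finitely many disjoint $\epsilon$-slabs such that each measured minimal set meets the interior of one of them.
\end{prop}

We need one local construction. Over an annulus $[0,1]\times S^1$ immersed in a leaf, write
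\[
T\F=\ker(dz-P\,dx-Q\,dy),
\]
where $P$ and $Q$ are Lipschitz and vanish at $z=0$. Call a Lipschitz function $w(x,y)$ {\sl ascending} if $\partial_xw-P(x,y,w)$ is almost everywhere bounded below by a positive constant. Since $P$ is continuous, this property survives mollification at a small scale, and the mollification can be localized with a fixed cutoff function. On the graph of a smooth ascending function, $\alpha(\partial_x)>0$.

Let $\Pi_{x,y}$ denote holonomy in the $x$-direction, from the fiber over $(0,y)$ to the fiber over $(x,y)$.

\begin{lemma}\label{ramp}
Let $w_0,w_1:S^1\to\R$ have $C^1$ norm at most $\delta$, where $\delta$ is small, and suppose that $\Pi_{1,y}(w_0(y))<w_1(y)$ for all $y$. Then there is an ascending function $w$, of Lipschitz norm $O(\delta)$, with $w(i,\cdot)=w_i$ for $i=0,1$. If $w_0>0$, then $w>0$.
\end{lemma}

\begin{proof}
Set
\[
w(x,y)=\Pi_{x,y}\Big((1-x)\,w_0(y)+x\,\Pi_{1,y}^{-1}(w_1(y))\Big).
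\]
The maps $\Pi_{x,y}$ are increasing and uniformly bi-Lipschitz. The argument of $\Pi_{x,y}$ has positive $x$-derivative, so $w$ is ascending. Holonomy along a path of length $d\le1$ moves the height $z$ by $O(d|z|)$. Since $\Pi_{x',y'}$ differs from $\Pi_{x,y}$ by composition with such maps, $\Pi_{x,y}^{\pm1}(z)$ is $O(|z|)$-Lipschitz in $(x,y)$. This gives the bound on $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{slabs}]
Distinct minimal sets are disjoint and compact. It therefore suffices to find, in any given neighborhood of a measured minimal set $\Lambda$, an $\epsilon$-slab whose interior meets $\Lambda$.

\smallskip
{\sl Case 1: $\Lambda$ is a torus leaf $\R^2/\mathbb Z^2$.} The two generators have commuting holonomy maps $a,b$. These have no small positive common fixed point, since there are finitely many compact leaves. Suppose that $a$ fixes a small $p>0$. Iterating the appropriate one of $b^{\pm1}$ on $p$ gives a decreasing sequence of fixed points of $a$. Its limit is a common fixed point, so the limit is $0$, and $b$ has no fixed point in $(0,p]$. Thus one of $a,b$ has no small positive fixed point.

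After interchanging or reversing the coordinates, we have $\Pi_{1,y}(z)<z$ for all $y$ and all small $z>0$. Apply Lemma~\ref{ramp} with $w_0=w_1=\delta$, and mollify on the torus. We obtain a positive, $C^1$ small function on whose graph $dy\wedge\alpha$ is nowhere zero. The same argument gives a graph below $\Lambda$, on which $dx\wedge\alpha$ or $dy\wedge\alpha$ is nowhere zero. Parametrize the region between the two graphs by linear interpolation. Its level tori are $C^1$ small graphs, and they are $\pi_1$-injective by Theorem~\ref{novikov}. After changing the sign of $y$ if necessary, this region is an $\epsilon$-slab.

\smallskip
{\sl Case 2: $\Lambda$ contains a cylinder leaf $L$.} Let $A=[-1,2]\times S^1$ be an essential annulus in $L$. As in Section~\ref{minimal}, there are graphs $A_t$ for $t\in\Lambda\cap J$, and they are $C^1$ small when $J$ is short. Those that lie in $L$ form a locally finite family of disjoint annuli, all essential by Theorem~\ref{novikov}. Traveling out one end of $L$, we cross $A_{t_1},A_{t_2},\dots$ in turn, each in the direction of either increasing or decreasing $x$. By minimality this end accumulates on all of $\Lambda$, so the $t_i$ are dense in $\Lambda\cap J$.

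There are $i<j$ such that $A_{t_i}$ and $A_{t_j}$ are crossed in the same direction and no $t_k$ with $i<k<j$ lies between $t_i$ and $t_j$. Otherwise the directions would alternate, and each $t_{i+1}$ would lie between $t_i$ and $t_{i+2}$. The sequence would then be monotone, and so it could not be dense in a set without isolated points.

Let $E\subset L$ be the compact annulus made up of $A_{t_i}$, $A_{t_j}$ and the part of $L$ between them. Since the directions agree and $L$ is oriented, we can identify $E$ with $[-1,\ell+2]\times S^1$ so that its coordinates are $(x,y)$ on one of the two end annuli, called $A_p$, and $(x+\ell,y)$ on the other, called $A_q$. Assume $p>q$. The other case follows by reversing the transverse orientation.

Push the part $1\leq x\leq\ell$ of $E$ along $\Phi$ for time $\delta e^{Cx}$. The slopes of $\F$ over $E$ are $O(|z|)$. So, if $C$ is large and $\delta$ is small, $\alpha(\partial_x)>0$ on the pushed annulus. Over $[-1,0]\times S^1\subset A$, one of its ends lies just above $A_q$. Over $[1,2]\times S^1$, the other lies just above $A_p$. Use Lemma~\ref{ramp} to join these ends by an ascending graph over $[0,1]\times S^1$, and smooth the result over $A$. We obtain a torus $T$, nearly tangent to $\F$ and close to $\Lambda$, on which $\alpha(\partial_x)>0$.

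By the choice of $i$ and $j$, the part $2\leq x\leq\ell-1$ of $E$ misses the closed region between $A_q$ and $A_p$ over $[0,1]\times S^1$. Hence $T$ is embedded when $\delta$ is small.

The ascending graph starts below $A_p$ and ends above it, and it crosses $A_p$ exactly once for each $y$. So $T\cap L$ contains a loop $\gamma$ that is essential in $L$ and is homotopic in $T$ to the $y$-circle. The $x$-circle $\sigma$ is a closed transversal. For $n\neq0$, the class $\gamma^m\sigma^n$ is represented by a leafwise loop followed by a closed transversal, and hence by a closed transversal. For $n=0$ and $m\ne0$, it is nontrivial in $\pi_1L$. By Theorem~\ref{novikov}, $T$ is $\pi_1$-injective. A thin tubular neighborhood of $T$, with suitably oriented coordinates, is the required slab, with $\omega_0=\omega_1=\pm dy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{atoroidal}]
Apply Theorem~\ref{reduce}. Since $M$ contains no slab, Proposition~\ref{slabs} shows that the approximating foliations have no measured minimal set. So they have no invariant measure, and Theorem~\ref{reeb} applies to them.
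\end{proof}

\section{Extension across the slabs}\label{extension}

It remains to fill each slab with a contact form whose Reeb flow is linear on the tori. Reeb flows tangent to incompressible tori are used in the same way by Colin and Honda \cite{CH}. Here the filling must also stay close to $\F$.

\begin{lemma}\label{fill}
Let $N$ be an $\epsilon$-slab. Let $\lambda$ be a positive contact form near $\partial N$ such that $\alpha\wedge d\lambda>0$, and such that $dz\wedge\omega_i\wedge\lambda>0$ along $T^2\times\{i\}$. Suppose that $\lambda/|\lambda|$ is within $\epsilon$ of $\alpha$. Then there are a positive contact form $\tilde\lambda$ on $N$ and a number $\delta>0$ such that
\begin{enumerate}
\item $\tilde\lambda$ agrees with $\lambda$ to infinite order along $\partial N$,
\item $\tilde\lambda/|\tilde\lambda|$ is within $O(\epsilon)$ of $\alpha$,
\item for $\delta\leq z\leq1-\delta$, the Reeb flow preserves $T^2\times\{z\}$ and is linear on it, and
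\item on the rest of $N$, the Reeb flow is transverse to $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a path of constant forms
\[
\sigma_z=r(z)\big(\cos\theta(z)\,dx+\sin\theta(z)\,dy\big),\qquad r>0,\quad\theta'<0,
\]
with $\sigma_0=\omega_0$ and $\sigma_1=-\omega_1$. Take $r'(0)$ and $-r'(1)$ to be large and positive. The derivative $\sigma_z'$ at $z=i$ then points nearly in the direction of $\omega_i$, so $dz\wedge\sigma_z'\wedge\alpha>0$ along $\partial N$.

Put $\sigma=dz+c\,\sigma_z$, with $c>0$ so small that $\sigma/|\sigma|$ is within $2\epsilon$ of $\alpha$. Then $d\sigma=c\,dz\wedge\sigma_z'$, and
\[
\sigma\wedge d\sigma=-c^2r^2\theta'\,dx\wedge dy\wedge dz>0 .
\]
The Reeb flow of $\sigma$ is tangent to the tori and linear on each of them, and $\alpha\wedge d\sigma>0$ near $\partial N$. Choose a constant $B$ so large that the two 3-forms
\begin{equation}\label{signs}
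dz\wedge(B\sigma-\lambda)\wedge\alpha\qquad\text{and}\qquad dz\wedge\sigma\wedge\lambda
\end{equation}
are both positive near $z=0$ and both negative near $z=1$.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\chi_0'>0$ on $(0,1)$. For small $\delta$, put
\[
\chi(z)=\chi_0\big(z/\delta\big)\,\chi_0\big((1-z)/\delta\big),\qquad\tilde\lambda=(1-\chi)\lambda+\chi B\sigma .
\]
Properties (1) and (3) are immediate. Property (2) holds because $\tilde\lambda$ is a nonnegative combination of $\lambda$ and $\sigma$. With $\Xi=(1-\chi)\,d\lambda+\chi B\,d\sigma$, we have
\begin{align*}
\alpha\wedge d\tilde\lambda&=\chi'\,dz\wedge(B\sigma-\lambda)\wedge\alpha+\alpha\wedge\Xi,\\
\tilde\lambda\wedge d\tilde\lambda&=B\chi'\,dz\wedge\sigma\wedge\lambda+\tilde\lambda\wedge\Xi .
\end{align*}
Consider these in the two collars of width $\delta$. By the signs in \eqref{signs}, the terms containing $\chi'$ are nonnegative. Also $\alpha\wedge\Xi>0$, so the first line is positive.

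The form $\tilde\lambda\wedge\Xi$ is a polynomial in $\chi$ whose coefficients do not depend on $\delta$, and it is positive when $\chi=0$ or $\chi=1$. It is therefore bounded, and it is positive when $\chi\notin[c_0,1-c_0]$ for some $c_0>0$ independent of $\delta$. When $\chi\in[c_0,1-c_0]$, $|\chi'|$ is at least a positive constant times $1/\delta$. So the second line is positive for small $\delta$. Thus $\tilde\lambda$ is a positive contact form, and (4) holds.
\end{proof}

We can now assemble the proof of the main result.

\medskip
\noindent{\bf Theorem~\ref{main}.} {\it Every Reebless $C^{1,0}$ foliation $\F$ of $M\ne S^1\times S^2$ can be $C^0$ approximated by positive, and by negative, smooth hypertight contact structures. If $\F$ is taut, these are also weakly symplectically fillable.}

\begin{proof}
Since the orientation of $M$ can be reversed, it suffices to find positive contact structures. Fix $\epsilon>0$. Let $\G$ be a foliation given by Theorem~\ref{reduce} that is within $\epsilon$ of $\F$, and let $\alpha$ now denote the unit defining form of $\G$. Choose $\epsilon$-slabs for $\G$ by Proposition~\ref{slabs}, and let $X$ be the complement of their interiors. The set $X$ contains no measured minimal set, so it contains the support of no invariant measure.

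Theorem~\ref{relative} gives a form $\lambda=\lambda_+$ that is a positive contact form near $X$ and satisfies $\alpha\wedge d\lambda>0$ there. Choose it with $\lambda/|\lambda|$ within $\epsilon$ of $\alpha$, and so close to $\alpha$ that $dz\wedge\omega_i\wedge\lambda>0$ on the boundary tori of all the slabs. Extend $\lambda|_X$ across each slab by Lemma~\ref{fill}. The result is a smooth positive contact form on $M$ whose kernel is within $O(\epsilon)$ of $T\F$.

The regions $T^2\times[\delta,1-\delta]$ are invariant under its Reeb flow. A closed orbit in one of them is a closed orbit of a linear flow on a $\pi_1$-injective torus, so it is not contractible. Any other closed orbit is everywhere transverse to the Reebless foliation $\G$, so it is not contractible by Theorem~\ref{novikov}. Hence the contact structure is hypertight.

Finally, if $\F$ is taut, it is transverse to a smooth volume preserving flow \cite{CKR}. Every contact structure sufficiently close to $T\F$ is also transverse to this flow, and is therefore weakly symplectically fillable by \cite[Corollary~1.3]{KR}.
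\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} C.~Bonatti and S.~Firmo, \textit{Feuilles compactes d'un feuilletage g\'en\'erique en codimension 1}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994), 407--462.

\bibitem{Bow} J.~Bowden, \textit{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. \textbf{26} (2016), 1255--1296.

\bibitem{Cal} D.~Calegari, \textit{Leafwise smoothing laminations}, Algebr. Geom. Topol. \textbf{1} (2001), 579--585.

\bibitem{CC} A.~Candel and L.~Conlon, \textit{Foliations I}, Graduate Studies in Mathematics \textbf{23}, Amer. Math. Soc., 2000.

\bibitem{Col} V.~Colin, \textit{Structures de contact tendues sur les vari\'et\'es toro\"\i dales et approximation de feuilletages sans composante de Reeb}, Topology \textbf{41} (2002), 1017--1029.

\bibitem{CH} V.~Colin and K.~Honda, \textit{Constructions contr\^ol\'ees de champs de Reeb et applications}, Geom. Topol. \textbf{9} (2005), 2193--2226.

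\bibitem{CH2} V.~Colin and K.~Honda, \textit{Foliations, contact structures and their interactions in dimension three}, Surveys in Differential Geometry \textbf{25} (2020).

\bibitem{CKR} V.~Colin, W.~H.~Kazez and R.~Roberts, \textit{Taut foliations}, Comm. Anal. Geom. \textbf{27} (2019), 357--375.

\bibitem{DKN} B.~Deroin, V.~Kleptsyn and A.~Navas, \textit{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. \textbf{199} (2007), 199--262.

\bibitem{ET} Y.~Eliashberg and W.~Thurston, \textit{Confoliations}, University Lecture Series \textbf{13}, Amer. Math. Soc., 1998.

\bibitem{Hae} A.~Haefliger, \textit{Vari\'et\'es feuillet\'ees}, Ann. Scuola Norm. Sup. Pisa \textbf{16} (1962), 367--397.

\bibitem{Hof} H.~Hofer, \textit{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. \textbf{114} (1993), 515--563.

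\bibitem{KR} W.~H.~Kazez and R.~Roberts, \textit{$C^0$ approximations of foliations}, Geom. Topol. \textbf{21} (2017), 3601--3657; arXiv:1509.08382.

\bibitem{KR2} W.~H.~Kazez and R.~Roberts, \textit{$C^{1,0}$ foliation theory}, Algebr. Geom. Topol. \textbf{19} (2019); arXiv:1605.03020.

\bibitem{Li} T.~Li, \textit{Laminar branched surfaces in 3-manifolds}, Geom. Topol. \textbf{6} (2002), 153--194.

\bibitem{Mas} T.~Massoni, \textit{Taut foliations and contact pairs in dimension three}, arXiv:2405.15635.

\bibitem{Mas2} T.~Massoni, \textit{Taut foliations through a contact lens}, arXiv:2608.29989.

\bibitem{Nov} S.~P.~Novikov, \textit{Topology of foliations}, Trans. Moscow Math. Soc. \textbf{14} (1965), 268--304.

\bibitem{Pla} J.~F.~Plante, \textit{Foliations with measure preserving holonomy}, Ann. of Math. \textbf{102} (1975), 327--361.

\bibitem{Sol} V.~V.~Solodov, \textit{Components of topological foliations}, Math. USSR Sb. \textbf{47} (1984), 329--343.

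\bibitem{Sul} D.~Sullivan, \textit{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem{Tsu} T.~Tsuboi, \textit{Hyperbolic compact leaves are not $C^1$-stable}, in Geometric Study of Foliations (Tokyo, 1993), World Scientific, 1994.

\bibitem{You} L.-S.~Young, \textit{Entropy of continuous flows on compact 2-manifolds}, Topology \textbf{16} (1977), 469--471.

\bibitem{Zh} B.~Zhang, \textit{Monopoles and foliations without holonomy-invariant transverse measure}, arXiv:1603.08136.

\bibitem{Zung} J.~Zung, \textit{Reeb flows transverse to foliations}, Geom. Topol. \textbf{28} (2024); arXiv:2103.01325.

\end{thebibliography}

\end{document}
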